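\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,tabularx}
\usepackage[ruled]{algorithm2e}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\MMS}{\texttt{MMS}}
\newcommand{\APS}{\texttt{APS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Fair Allocation under Gross Substitutes:\\ Indivisibility Costs Each Agent One Good}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fair allocation of indivisible goods to agents with gross substitutes valuations, a class that contains additive, matroid rank, weighted matroid rank and assignment valuations. We show that every fractional allocation can be rounded so that each agent is at most one good short of their fractional utility. This extends the classical rounding theorem for additive valuations to all gross substitutes, with no loss in the guarantee. It yields allocations that achieve each of the following up to one good per agent: (a) the fractional optimum of any monotone justice criterion, (b) the maximin and AnyPrice shares, and (c) a competitive equilibrium for arbitrary entitlements. It also shows that $\frac12$-maximin share allocations exist for gross substitutes. The same method proves the conjecture of Aharoni, Berger, Kotlar and Ziv on fair representation in the intersection of two matroids, in a stronger weighted form with the optimal constant. These results rest on a fixed point argument. We also give a deterministic polynomial time rounding algorithm that loses $O(\log m\log n)$ goods per agent, for $n$ agents and $m$ goods.
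\end{abstract}

\section{Introduction}\label{sec:intro}
Consider a university that assigns course seats to students. A student can take only so many courses, and only one in each time slot. Among the schedules that obey these rules, some are better than others: a seat in a required course may be worth several electives. If seats could be divided, or if only expected utilities mattered, the university would have an easy task. The achievable utility vectors would form a convex set, and it could pick the leximin point, the Nash point or a market equilibrium. But each student attends one actual schedule, and a fair lottery is little comfort to a student who loses it. We would like to know how close a single assignment can come to the divisible ideal, for all students at once.

The answer is well understood in two cases. When valuations are \emph{additive}, a fractional allocation can be rounded so that each agent loses at most one good \cite{LST90,BD05}. Additive valuations express how much a student wants each course, but not the scheduling rules. When valuations are \emph{matroid rank functions}, the General Yankee Swap algorithm of Viswanathan and Zick \cite{VZ23} optimizes a wide range of justice criteria exactly. Matroid rank valuations express the rules, but treat all desirable courses alike.

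\emph{Gross substitutes} valuations \cite{KC82} express both, and neither method extends to them. Yankee Swap moves goods along a path on which every intermediate agent is indifferent to the exchange. Once goods have different values, a path may visit the same agent many times and cost them something at each visit. Additive rounding uses the fact that a basic solution splits few goods. Under gross substitutes, a basic solution can split every good, even with two agents. We show that the additive guarantee holds nonetheless:
\begin{quote}
\textit{under gross substitutes, whatever a fractional allocation gives the agents, an integral allocation gives them up to one good each.}
\end{quote}

\subsection{Our Contribution}
A fractional allocation $x$ gives agent $i$ a vector $x_i$ of shares of the goods. Its value $\bar v_i(x_i)$ is the expected value of the agent's best lottery over bundles with these marginals. Our main result is the following.

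\begin{theorem}\label{thm:main}
Suppose that all agents have gross substitutes valuations. For every fractional allocation $x^*$, there are an allocation $X$ and goods $g_1,\dots,g_n$ such that
\[
v_i(X_i+g_i)\ \ge\ \bar v_i(x^*_i)\qquad\text{for every agent } i .
\]
\end{theorem}
There is no multiplicative loss, and the additive loss does not grow with the number of agents or goods. Different choices of $x^*$ give different fairness guarantees, which are listed in Table~\ref{tab:summary}.

\begin{table}[t]
\centering
\begin{tabularx}{\textwidth}{lX}
\toprule
\textbf{Justice Criterion} & \textbf{Guarantee under Gross Substitutes}\\
\midrule
Weighted leximin, Nash, $p$-mean (Cor.~\ref{cor:criteria}) & The fractional optimum, up to one good per agent\\
\midrule
Fair shares (Cor.~\ref{cor:shares}) & Proportional, AnyPrice and maximin shares, up to one good\\
\midrule
Approximate maximin share (Cor.~\ref{cor:half}) & $v_i(X_i)\ge\frac12\MMS_i$\\
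\midrule
Competitive equilibrium (Thm.~\ref{thm:market}) & Every bundle is affordable, and optimal up to one good\\
\midrule
Envy-freeness with efficiency (Cor.~\ref{cor:envy}) & Both hold up to adding one good per agent\\
\bottomrule
\end{tabularx}
\caption{Consequences of our rounding theorem.}
\label{tab:summary}
\end{table}

Our second result concerns groups that compete under two matroid constraints. Let $E$ be a set that can be partitioned into $\ell$ independent sets in each of two matroids. Aharoni, Berger, Kotlar and Ziv \cite{ABKZ17} conjectured that for every partition $E_1,\dots,E_k$ of $E$, some common independent set contains at least $\lfloor |E_j|/\ell\rfloor-1$ elements of each part. We prove this conjecture (Corollary~\ref{cor:abkz}). More generally, every point of a matroid intersection polytope can be rounded so that each part loses less than twice the weight of its heaviest element (Theorem~\ref{thm:matroids}). The factor two is optimal.

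Both results are existence theorems. Our third result is a deterministic polynomial time version of Theorem~\ref{thm:main}, in which each agent is short of $O(\log m\log n)$ goods (Theorem~\ref{thm:algo}).

\subsection{Our Techniques}
The obstacle to rounding is that fractions propagate. If an agent splits a slot in their schedule between two goods, the rest of each good goes to other agents, who must split slots of their own, and so on. We stop this propagation with a market that \emph{undercounts fractional demand}: a share of a good is counted as almost nothing unless it is almost the whole good. In an equilibrium of this market, an agent can split a slot while their neighbors remain nearly integral. Undercounting only relaxes the supply constraints, so every agent can still reach their target utility.

We then count degrees of freedom. After a generic perturbation, the number of split slots is at most the number of agents whose utility constraint is tight. We choose the targets so that no integral bundle meets them exactly. Each tight agent therefore needs a split slot of their own, and so nobody has two.

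For the algorithm, we observe that the fractional part of a basic solution consists of $O(n)$ chains. We cut the chains into short pieces, spread the cuts evenly over the agents, and move to a new basic solution.

\subsection{Related Work}
The additive case of Theorem~\ref{thm:main} comes from the rounding method of Lenstra, Shmoys and Tardos \cite{LST90}, which Bez\'akov\'a and Dani \cite{BD05} applied to fair allocation. Barman and Krishnamurthy \cite{BK19} round additive market equilibria up to one good. Chekuri et al.\ \cite{CKKM24} round the multilinear extension of a submodular valuation up to one good. That benchmark can be smaller than $\bar v_i$ by a factor approaching $1-1/e$, even for matroid rank valuations. Mackenzie and Suzuki \cite{MS26} show that envy-freeness up to one good is incompatible with fractional Pareto optimality for weighted matroid rank valuations.

For matroid intersection with linear side constraints, Berger et al.\ \cite{BBGS11} handle one objective and one budget at the cost of a constant number of elements. Chekuri, Vondr\'ak and Zenklusen \cite{CVZ11} handle many constraints by randomized rounding, which loses a factor $1-\varepsilon$ and needs small weights. Akrami et al.\ \cite{ALRV25} verify the conjecture of \cite{ABKZ17} when the two matroids are dual to each other, the ground set is the disjoint union of two bases, and there are at most three parts. B\'erczi et al.\ \cite{BLRT26} prove a weighted equitability theorem for a single matroid.

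Our proofs borrow several ideas. Fixed points over welfare weights, combined with generic perturbation, appear in the work of Igarashi and Meunier \cite{IM25} and Mahara \cite{Mah26}. The guarantee of one defect per constraint has a precedent in the fair splitting of colored paths by Alishahi and Meunier \cite{AM17}. The halving scheme in our algorithm follows the necklace splitting algorithm of Alon and Graur \cite{AG21}. The new ingredient is the undercounting market, which makes an exact count of defects possible for arbitrary matroids.

\section{Preliminaries}\label{sec:prelim}
We write $[k]=\{1,\dots,k\}$, and we write $S+g$ and $S-g$ for $S\cup\{g\}$ and $S\setminus\{g\}$. For a vector $x$ and a set $S$, let $x(S)=\sum_{e\in S}x_e$. We identify a set with its indicator vector, and $\chi_e$ is the $e$-th unit vector.

The set of \emph{agents} is $N=[n]$, and $G$ is a set of $m\ge1$ \emph{goods}. Agent $i$ has a monotone \emph{valuation} $v_i:2^G\to\R_{\ge0}$ with $v_i(\emptyset)=0$. An \emph{allocation} $X$ consists of disjoint bundles $X_1,\dots,X_n$; the unallocated goods form the set $X_0$.

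We use the characterization of gross substitutes due to Fujishige and Yang \cite{FY03}. A valuation $v$ is \emph{gross substitutes} if for all $S,T\subseteq G$ and $a\in S\setminus T$,
\begin{equation}\label{eq:gs}
v(S)+v(T)\le\max\Big\{v(S-a)+v(T+a),\ \max_{b\in T\setminus S}\big[v(S-a+b)+v(T+a-b)\big]\Big\}.
\end{equation}
A bundle is \emph{demanded} at prices $q\in\R^G$ if it maximizes $v(S)-q(S)$. Gross substitutes valuations are submodular, they include all weighted matroid rank functions, and a demanded bundle can be found with polynomially many value queries \cite{PL17}.

\subsection{Exchange Polytopes}
\begin{definition}
A polytope $P\subseteq[0,1]^E$ is an \emph{exchange polytope} if its vertices are $0/1$ vectors and each of its edges is parallel to a vector of the form $\chi_a$ or $\chi_a-\chi_b$.
\end{definition}
These are also known as generalized matroid polytopes. The \emph{demand polytope} $Q(v,q)$ is the convex hull of the bundles demanded at $q$. The \emph{independence polytope} of a matroid is the convex hull of its independent sets. The next two lemmas are standard.

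\begin{lemma}\label{lem:exchange}
Demand polytopes of gross substitutes valuations, independence polytopes of matroids, and products of exchange polytopes are exchange polytopes.
\end{lemma}
\begin{proof}
Let $S$ and $T$ be adjacent vertices of $Q(v,q)$, named so that there is some $a\in S\setminus T$. By \eqref{eq:gs}, there are demanded bundles $S',T'$ with the same midpoint as $S,T$, where $S'=S-a$ or $S'=S-a+b$. Both lie on the edge between $S$ and $T$, so $S'=T$. The independent sets of a matroid are the bundles that its rank function demands when all prices are $1$. An edge of a product is a translate of an edge of one factor.
\end{proof}

Let $F(x)=\{e:0<x_e<1\}$ be the set of \emph{fractional} coordinates of $x$. For $x\in P$, let $P[x]$ be the smallest face of $P$ that contains $x$, and let $L_P(x)$ be the linear space parallel to it. Thus $d\in L_P(x)$ if and only if $x\pm\varepsilon d\in P$ for all small $\varepsilon>0$. Every point of $P[x]$ agrees with $x$ outside $F(x)$.

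\begin{lemma}\label{lem:blocks}
Let $P$ be an exchange polytope and $x\in P$. There are disjoint nonempty subsets of $F(x)$, called the \emph{blocks} of $x$, such that $L_P(x)$ consists of the vectors that are supported on $F(x)$ and sum to zero on each block. For each block $B$ and each vertex $S$ of $P[x]$, we have $|S\cap B|=x(B)$. In particular, $1\le x(B)\le|B|-1$.
\end{lemma}
\begin{proof}
The space $L_P(x)$ is spanned by the edge directions of $P[x]$. Form a graph on $F(x)$ and one extra vertex $*$. Join $a$ to $b$ for each edge direction $\chi_a-\chi_b$, and join $a$ to $*$ for each edge direction $\chi_a$. Let the blocks be the components that do not contain $*$. The edge directions span exactly the space described. Since $S-x\in L_P(x)$, we get $|S\cap B|=x(B)$. This integer lies strictly between $0$ and $|B|$.
\end{proof}
We write $b_P(x)$ for the number of blocks. In a product, the blocks of a point are the blocks of its components in the factors.

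\subsection{Fractional Allocations}
A \emph{fractional allocation} is a tuple $x=(x_1,\dots,x_n)$ of vectors in $[0,1]^G$ with $\sum_i x_{ig}\le1$ for every good $g$. Agent $i$ evaluates it by the \emph{concave closure}
\[
\bar v_i(x_i)=\max\big\{\Ex[v_i(S)] : S\text{ is a random bundle with }\Pr[g\in S]=x_{ig}\text{ for all }g\big\}.
\]
The function $\bar v_i$ is continuous, concave and monotone. The marginals of any lottery over allocations form a fractional allocation $x$, and agent $i$'s expected utility in that lottery is at most $\bar v_i(x_i)$.

\begin{lemma}\label{lem:support}
For every $x_i\in[0,1]^G$, there is $q_i\in\R^G$ such that $x_i\in Q(v_i,q_i)$ and every vertex $S$ of $Q(v_i,q_i)$ satisfies $v_i(S)-\bar v_i(x_i)=q_i(S)-q_i\cdot x_i$.
\end{lemma}
\begin{proof}
By linear programming duality, $\bar v_i(x_i)$ is the minimum of $\pi+q\cdot x_i$ subject to $\pi+q(S)\ge v_i(S)$ for all $S$. Let $(\pi,q_i)$ be optimal. By complementary slackness, an optimal lottery uses only bundles whose constraint is tight. Hence $\pi=\max_S[v_i(S)-q_i(S)]$, and both claims follow.
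\end{proof}

\section{Rounding up to One Good}\label{sec:rounding}

\subsection{A Market that Undercounts Fractional Demand}
Let $E$ be a nonempty finite set, let $P\subseteq[0,1]^E$ be an exchange polytope, and let $R$ be the independence polytope of a matroid on $E$. We think of $P$ as demand and of $R$ as supply. Fix a number $\eta$ with
\begin{equation}\label{eq:eta}
0<\eta\le\frac1{8|E|^2}.
\end{equation}
Let $\sigma:[0,1]\to[0,1]$ be the piecewise linear function through the points $(0,0)$, $(1-\eta,\eta)$ and $(1,1)$. It is an increasing bijection, and $\sigma(s)\le s$ for all $s$. We apply it to vectors coordinatewise, so $F(\sigma(x))=F(x)$. In our market, a demand of $x$ requires a supply of only $\sigma(x)$.

The market also has $k$ side constraints $h_j(x)\ge0$. It tries to enforce constraint $j$ by adding a multiple $\lambda_jc_j$ of a given vector to the objective of the demand side.

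\begin{lemma}\label{lem:market}
Let $x^*\in P\cap R$, let $c_1,\dots,c_k\in\R^E$, let $h_1,\dots,h_k:P\to\R$ be continuous, and let $\delta>0$. There are $x\in P$ and $\lambda\in[0,1]^k$ such that $u=\sigma(x)$ lies in $R$ and the following hold.
\begin{description}
\item[(M1) --- Complementarity:] If $\lambda_j>0$ then $h_j(x)\le0$. If $\lambda_j<1$ then $h_j(x)\ge0$.
\item[(M2) --- Efficiency:] $\sum_j\lambda_j\,c_j\cdot(x-x^*)\ge-\delta$.
\item[(M3) --- Sparsity:] $|F(x)|-b_P(x)-b_R(u)\le|\{j:0<\lambda_j<1\}|$.
\end{description}
\end{lemma}
\begin{proof}
\textbf{Perturbation.} There are finitely many spaces of the form $L=L_P(x)\cap L_R(u)$. For each such $L$, and all disjoint $J,J_1\subseteq[k]$ with $|J|<\dim L$, the set
\[
L^\perp+\operatorname{span}\{c_j:j\in J\}-\sum_{j\in J_1}c_j
\]
is a proper affine subspace of $\R^E$. Choose $\xi$ outside all of these sets, with $\|\xi\|_1\le\delta$. Let $c(\lambda)=\xi+\sum_j\lambda_jc_j$. Choose $K>0$ with $\|c(\lambda)\|_\infty\le K$ for all $\lambda\in[0,1]^k$, and let $Y=2K|E|+1$.

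\smallskip\noindent\textbf{Fixed point.} We claim that there is a tuple $(x,u,y,\lambda)$ such that
\begin{align*}
x&\text{ maximizes }(c(\lambda)-y)\cdot x\text{ over }P, &
y&\text{ maximizes }y\cdot(\sigma(x)-u)\text{ over }[0,Y]^E,\\
u&\text{ maximizes }y\cdot u\text{ over }R, &
\lambda&\text{ minimizes }\textstyle\sum_j\lambda_jh_j(x)\text{ over }[0,1]^k,
\end{align*}
where in each condition the other three variables are held fixed. Each objective is linear in its own variable and continuous in the whole tuple. The best response correspondence therefore has nonempty convex values and a closed graph, and Kakutani's theorem gives the tuple. The condition on $\lambda$ is (M1). The condition on $y$ says that
\begin{equation}\label{eq:prices}
y_e>0\ \Rightarrow\ \sigma(x_e)\ge u_e,\qquad\qquad y_e<Y\ \Rightarrow\ \sigma(x_e)\le u_e .
\end{equation}

\smallskip\noindent\textbf{Market clearing.} Suppose that some price equals $Y$. Sort the number $0$ and the $|E|$ prices. Two consecutive numbers differ by more than $2K$; let $U$ be the set of elements priced above this gap.

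Every vertex of $P$ that maximizes $c(\lambda)-y$ also minimizes the number of elements of $U$. Otherwise, some edge at this vertex decreases that number. Such an edge removes an element $a\in U$ and adds at most one element $b\notin U$. By the choice of the gap, this strictly improves the objective, a contradiction. Since $x$ is a convex combination of optimal vertices, $x(U)\le x^*(U)$. In the same way, every vertex of $R$ that maximizes $y$ also maximizes the number of elements of $U$, so $u(U)\ge x^*(U)$. On the other hand, \eqref{eq:prices} gives $u_e\le\sigma(x_e)\le x_e$ for each $e\in U$. Hence $u_e=\sigma(x_e)$ on $U$, which contains every element of price $Y$.

Whether or not some price equals $Y$, we now have $u\ge\sigma(x)$, with equality wherever $y_e>0$. Since $R$ is downward closed, $\sigma(x)$ lies in $R$ and also maximizes $y$ over $R$. We may therefore take $u=\sigma(x)$.

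\smallskip\noindent\textbf{Efficiency.} Using the optimality of $x$, the inequality $x\ge u$, and the optimality of $u$, we get
\[
c(\lambda)\cdot(x-x^*)\ \ge\ y\cdot(x-x^*)\ \ge\ y\cdot(u-x^*)\ \ge\ 0 .
\]
Since $|\xi\cdot(x-x^*)|\le\delta$, this gives (M2).

\smallskip\noindent\textbf{Sparsity.} By optimality, $c(\lambda)-y$ is orthogonal to $L_P(x)$ and $y$ is orthogonal to $L_R(u)$. So $c(\lambda)\in L^\perp$ for $L=L_P(x)\cap L_R(u)$. Let $J=\{j:0<\lambda_j<1\}$ and $J_1=\{j:\lambda_j=1\}$. The choice of $\xi$ implies $\dim L\le|J|$. By Lemma~\ref{lem:blocks}, $L$ is defined inside $\R^{F(x)}$ by $b_P(x)+b_R(u)$ linear equations. This gives (M3).
\end{proof}

The purpose of $\sigma$ is to let us charge the blocks of $x$ and the blocks of $u$ to different coordinates. Call a fractional coordinate \emph{high} if $x_e>1-\eta$, or equivalently if $u_e>\eta$.

\begin{lemma}\label{lem:charging}
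Let $x\in P$ and $u=\sigma(x)\in R$.
\begin{enumerate}[(a)]
\item Every block of $x$ contains a coordinate with $x_e\le1-2\eta$.
\item Every block of $u$ contains a high coordinate.
\item If there are exactly $b_R(u)$ high coordinates, then $I=\{e\in E:x_e>1-\eta\}$ is independent in the matroid that defines $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
A block $B$ of $x$ has $\sum_{e\in B}(1-x_e)\ge1>2\eta|E|$, which gives (a). A block $B$ of $u$ has $u(B)\ge1>\eta|E|$, which gives (b). In case (c), each high coordinate is the only high coordinate in some block of $u$. Hence $u_e\ge1-\eta|E|$ for all $e\in I$. The rank of $I$ is at least $u(I)\ge|I|-\eta|E|^2>|I|-1$.
\end{proof}

\subsection{Analysis}
We prove a two-sided statement, from which Theorem~\ref{thm:main} follows at once. The second side is needed for budgets in Section~\ref{sec:equilibrium}.

\begin{theorem}\label{thm:sandwich}
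Let $x^*$ be a fractional allocation. For each $i\in N$, let $Q_i\subseteq[0,1]^G$ be an exchange polytope that contains $x_i^*$, and let $q_i\in\R^G$. There is an allocation $X$ such that for each $i$, the polytope $Q_i$ has vertices $S_i^-$ and $S_i^+$ with
\[
X_i\subseteq S_i^\pm,\qquad |S_i^\pm\setminus X_i|\le1,\qquad q_i(S_i^-)\le q_i\cdot x_i^*\le q_i(S_i^+).
\]
\end{theorem}
\begin{proof}
Let $E=N\times G$ and $P=\prod_iQ_i$. Let $R$ be the set of fractional allocations, which is the independence polytope of a partition matroid. Write $t_i=q_i\cdot x_i^*$. Choose $\gamma>0$ such that for all $i\in N$ and $S\subseteq G$,
\begin{equation}\label{eq:gap}
q_i(S)=t_i\qquad\text{or}\qquad|q_i(S)-t_i|\ge2\gamma .
\end{equation}
Choose $\eta$ satisfying \eqref{eq:eta} such that $m\eta\|q_i\|_1<\gamma$ for all $i$.

We use two side constraints for each agent. For $j=(i,\pm)$, let $c_j$ equal $\pm q_i$ on the coordinates of agent $i$ and zero elsewhere, and let $h_j(x)=c_j\cdot(x-x^*)+\gamma$. Apply Lemma~\ref{lem:market} with $\delta=\gamma/2$.

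\smallskip\noindent\textbf{All side constraints hold.} By (M1), $c_j\cdot(x-x^*)\le-\gamma$ whenever $\lambda_j>0$. So (M2) gives $\sum_j\lambda_j\le\frac12$. Thus every $\lambda_j$ is below $1$, and (M1) gives
\begin{equation}\label{eq:near}
|q_i\cdot x_i-t_i|\le\gamma\qquad\text{for all }i .
\end{equation}
Let $T$ be the set of agents for which \eqref{eq:near} is an equality. Only agents in $T$ have a positive multiplier, and each has at most one.

\smallskip\noindent\textbf{Counting.} Call a fractional coordinate \emph{low} if it is not high. Let $d_i$ be the number of low coordinates of $x_i$ minus the number of blocks of $x_i$. Let $d_0$ be the total number of high coordinates minus $b_R(u)$. By Lemma~\ref{lem:charging}, all of these numbers are nonnegative. Property (M3) gives
\begin{equation}\label{eq:count}
d_0+\sum_{i\in N}d_i\le|T| .
\end{equation}

Define $X_i=\{g:x_{ig}>1-\eta\}$. Let $S$ be a random vertex of $Q_i[x_i]$ with mean $x_i$, and let $\mathcal E$ be the event $X_i\subseteq S$. By the union bound, $\mathcal E$ fails with probability at most $m\eta<1$. Any two values of $q_i(S)$ differ by at most $\|q_i\|_1$, so
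\begin{equation}\label{eq:cond}
\big|\,\Ex[q_i(S)\mid\mathcal E]-q_i\cdot x_i\,\big|\le m\eta\|q_i\|_1<\gamma .
\end{equation}
Every element of $S\setminus X_i$ is low. By Lemma~\ref{lem:blocks}, $S$ misses an element of each block of $x_i$, and under $\mathcal E$ the missing element must be low. Therefore,
\begin{equation}\label{eq:extra}
|S\setminus X_i|\le d_i\qquad\text{whenever $\mathcal E$ occurs.}
\end{equation}

Suppose that $i\in T$ and $d_i=0$. Then $S=X_i$ under $\mathcal E$. Since $|q_i\cdot x_i-t_i|=\gamma$, inequality \eqref{eq:cond} gives $0<|q_i(X_i)-t_i|<2\gamma$. This contradicts \eqref{eq:gap}. Hence $d_i\ge1$ for every $i\in T$. Together with \eqref{eq:count}, this forces $d_0=0$ and $d_i\le1$ for every agent.

\smallskip\noindent\textbf{The allocation.} Since $d_0=0$, the bundles $X_i$ are disjoint by Lemma~\ref{lem:charging}(c). By \eqref{eq:near} and \eqref{eq:cond}, the value $\Ex[q_i(S)\mid\mathcal E]$ lies strictly between $t_i-2\gamma$ and $t_i+2\gamma$. So $\mathcal E$ contains an outcome $S_i^+$ with $q_i(S_i^+)>t_i-2\gamma$ and an outcome $S_i^-$ with $q_i(S_i^-)<t_i+2\gamma$. By \eqref{eq:gap}, $q_i(S_i^-)\le t_i\le q_i(S_i^+)$. By \eqref{eq:extra}, each of the two sets consists of $X_i$ and at most one more good.
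\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q_i$ be the prices given by Lemma~\ref{lem:support} for $x_i^*$, and apply Theorem~\ref{thm:sandwich} with $Q_i=Q(v_i,q_i)$. Then $v_i(S_i^+)-\bar v_i(x_i^*)=q_i(S_i^+)-q_i\cdot x_i^*\ge0$. Choose $g_i$ with $S_i^+\subseteq X_i+g_i$.
\end{proof}

\section{Fair Representation in Two Matroids}\label{sec:matroids}
So far, each side constraint has involved the coordinates of one agent, and each block of $x$ has belonged to one agent. We now let the side constraints refer to an arbitrary partition that is unrelated to either matroid. For example, the elements may be the edges of a bipartite graph, and the parts may be groups that each want to be represented in a matching.

\begin{theorem}\label{thm:matroids}
Let $M_1$ and $M_2$ be matroids on $E$, and let $x^*$ lie in both independence polytopes. Let $E_1,\dots,E_k$ be a partition of $E$, let $w\in\R_{\ge0}^E$, and let $W_j>0$ be an upper bound on the weights in $E_j$. There is a common independent set $I$ with
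\[
w(I\cap E_j)\ >\ \sum_{e\in E_j}w_ex_e^*-2W_j\qquad\text{for every }j\in[k].
\]
\end{theorem}
\begin{proof}
By rescaling each part, we may assume that $W_j=1$. Let $P$ and $R$ be the independence polytopes of $M_1$ and $M_2$. Let $c_j$ equal $w$ on $E_j$ and zero elsewhere, and let $t_j=c_j\cdot x^*$. Choose $\gamma\in(0,\frac1{4k}]$ such that no number $t_j-1+\gamma$ is the weight of a subset of $E$. Choose $\eta$ satisfying \eqref{eq:eta}. Let $\rho:[0,1]\to[0,1]$ equal $0$ on $[0,1-2\eta]$, equal $1$ on $[1-\eta,1]$, and be linear in between. Apply Lemma~\ref{lem:market} with $\delta=\frac14$ and
\[
h_j(x)=\sum_{e\in E_j}w_e\,\rho(x_e)-(t_j-1+\gamma).
\]
Let $I=\{e:x_e>1-\eta\}$ and $J=\{j:0<\lambda_j<1\}$.

\smallskip\noindent\textbf{Counting.} In this proof, a fractional coordinate is \emph{low} if $x_e\le1-2\eta$, and \emph{middle} if it is neither low nor high. Property (M3) says that
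\[
\big(\#\text{low}-b_P(x)\big)+\#\text{middle}+\big(\#\text{high}-b_R(u)\big)\le|J| .
\]
Both terms in parentheses are nonnegative by Lemma~\ref{lem:charging}. For $j\in J$ we have $h_j(x)=0$, so by the choice of $\gamma$ the part $E_j$ contains a middle coordinate. It follows that both terms in parentheses are zero, that each part $E_j$ with $j\in J$ has exactly one middle coordinate, and that the other parts have none.

The set $I$ is independent in $M_2$ by Lemma~\ref{lem:charging}(c). It is independent in $M_1$ because its rank is at least $x(I)>|I|-1$.

\smallskip\noindent\textbf{All side constraints hold.} Each low coordinate $e$ is the only low coordinate in some block $B$ of $x$. Since $x(B)\le|B|-1$, we have $x_e\le2\eta|B|$. Let $\ell_j$ be the sum of $x_e$ over the low coordinates of $E_j$. The blocks are disjoint, so $\sum_j\ell_j\le2\eta|E|\le\frac14$.

If $\lambda_j>0$, then (M1) gives $w(I\cap E_j)\le t_j-1+\gamma$. Adding the contributions of the low and middle coordinates, we get
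\[
c_j\cdot(x-x^*)\le
\begin{cases}
\gamma+\ell_j & \text{if } j\in J,\\
\gamma+\ell_j-1 & \text{if }\lambda_j=1 .
\end{cases}
\]
If some $\lambda_j$ were equal to $1$, the sum in (M2) would be at most $k\gamma+\frac14-1\le-\frac12$, a contradiction. So every $\lambda_j$ is below $1$, and $h_j(x)\ge0$ for all $j$. Since $E_j$ has at most one middle coordinate, $w(I\cap E_j)+1\ge t_j-1+\gamma$.
\end{proof}

The conjecture of Aharoni, Berger, Kotlar and Ziv \cite{ABKZ17} (see also \cite{ALRV25}) is the case of unit weights and a uniform vector $x^*$.

\begin{corr}\label{cor:abkz}
Suppose that $E$ can be partitioned into $\ell$ independent sets of $M_1$, and also into $\ell$ independent sets of $M_2$. For every partition $E_1,\dots,E_k$ of $E$, there is a common independent set $I$ with $|I\cap E_j|\ge\lfloor|E_j|/\ell\rfloor-1$ for all $j$.
\end{corr}
\begin{proof}
The vector with all entries $1/\ell$ lies in both polytopes. By Theorem~\ref{thm:matroids}, there is a common independent set for which each integer $|I\cap E_j|$ exceeds $|E_j|/\ell-2$.
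\end{proof}

The factor $2$ in Theorem~\ref{thm:matroids} cannot be reduced, even for bipartite matchings with unit weights.

\begin{example}
Take $r$ disjoint $4$-cycles. For $j\in[r]$, let $E_j$ consist of two opposite edges of the $j$-th cycle, each with $x_e^*=1-\frac1r$. Let $E_0$ consist of all other edges, each with $x_e^*=\frac1r$. Every part has fractional size at least $2-\frac2r$. A matching that uses an edge of $E_0$ in cycle $j$ cannot use any edge of $E_j$. So every matching misses some part entirely.
\end{example}

\section{Time Complexity}\label{sec:time}
The proof of Theorem~\ref{thm:main} does not give an efficient algorithm. We now show that a polylogarithmic loss can be achieved in polynomial time. We assume that valuations are given by value oracles, and that the input includes a bound, in unary, on the bit length of their rational values. Logarithms are to base $2$.

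\begin{theorem}\label{thm:algo}
Given gross substitutes valuations and a rational fractional allocation $x^*$, one can compute in deterministic polynomial time an allocation $X$ and sets $Z_1,\dots,Z_n\subseteq G$ such that, for every agent $i$,
\[
v_i(X_i\cup Z_i)\ge\bar v_i(x_i^*)\qquad\text{and}\qquad|Z_i|\le32+128\log m\,(1+\log n).
\]
\end{theorem}

Let $q_i$ be given by Lemma~\ref{lem:support} for $x_i^*$, and let $Q_i=Q(v_i,q_i)$. The algorithm maintains a set $Z\subseteq N\times G$ of \emph{waived} pairs, which do not count against supply. It also maintains a point $x$ of the polytope
\[
K(Z)=\Big\{x\in\prod_iQ_i\ :\ q_i\cdot x_i\ge q_i\cdot x_i^*\ \text{ for all }i,\quad\sum_{i:(i,g)\notin Z}x_{ig}\le1\ \text{ for all }g\Big\}.
\]
Let $f_i$ be the number of fractional coordinates of $x_i$. Agent $i$ is \emph{active} if $f_i>0$.

We refer to the blocks of $x_i$ in $Q_i$ as \emph{agent blocks}. If the supply constraint of a good is tight and involves a fractional pair, the fractional pairs in that constraint form a \emph{supply block}. Every block has at least two pairs. A block with exactly two pairs is a \emph{link}; the values of its pairs sum to $1$. Each fractional pair has two \emph{ends}, an agent end and a supply end. An end lies in the block of that kind which contains the pair, and it is \emph{loose} if there is no such block. The links join the fractional pairs into paths and cycles, which we call \emph{chains}.

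\begin{lemma}\label{lem:chains}
A vertex $x$ of $K(Z)$ with $a$ active agents has at most $2a$ loose ends and at most $4a$ chains.
\end{lemma}
\begin{proof}
Let $D$ be the space of vectors that are supported on $F(x)$ and sum to zero on every block. If $d\in D$ satisfies $q_i\cdot d_i=0$ for all active $i$, then $x\pm\varepsilon d\in K(Z)$ for small $\varepsilon$, so $d=0$. Hence $\dim D\le a$, and $|F(x)|$ exceeds the number of blocks by at most $a$. Counting ends gives
\[
\#\text{loose ends}+\sum_{\text{blocks }B}(|B|-2)\le2a .
\]
This bounds the loose ends. Since $|B|\le3(|B|-2)$ for $|B|\ge3$, at most $6a$ ends lie outside links. Each path has two such ends, so there are at most $3a$ paths. A cycle alternates between agent links and supply links, so alternating signs along it gives a nonzero vector in $D$. Different cycles are disjoint, so there are at most $a$ cycles.
\end{proof}

\begin{algorithm}[t]
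\caption{Chain Cutting}\label{algo:cut}
\DontPrintSemicolon
$Z\gets\emptyset$, and $x\gets$ a vertex of $K(Z)$\;
\While{some agent is active}{
  \eIf{some active agent $i$ has $f_i<32$}{
    Add all fractional pairs of $i$ to $Z$\;
    Replace $x_i$ by a vertex $S$ of $Q_i[x_i]$ with $q_i(S)\ge q_i\cdot x_i$\;
  }{
    \tcp{Cutting round}
    Give each fractional pair of each agent $i$ the weight $1/f_i$\;
    Split each chain into consecutive \emph{pieces} of weight in $[\frac1{32},\frac1{16})$ and a remainder of weight below $\frac1{32}$\;
    Choose one pair in each piece, at most $32$ for each agent, and add these pairs to $Z$\;
  }
  $x\gets$ a vertex of the smallest face of $K(Z)$ that contains $x$\;
}
\Return $Z_i=\{g:(i,g)\in Z\}$ and $X_i=\{g:x_{ig}=1\}\setminus Z_i$ for all $i$\;
\end{algorithm}

The steps are given in Algorithm~\ref{algo:cut}. Each step keeps $x$ in $K(Z)$ and leaves its integral coordinates unchanged. In a cutting round, all weights are at most $\frac1{32}$, so the pieces can be formed greedily. To choose the pairs, assign each piece fractionally to the agents in proportion to their weight in it. An agent's pairs have total weight $1$, so each agent receives at most $32$ pieces. By the integrality of bipartite flows, there is an integral assignment with the same bound.

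\begin{lemma}\label{lem:halving}
In a cutting round, $f_i$ decreases by a factor of at least two for at least half of the active agents.
\end{lemma}
\begin{proof}
Let $x$ and $x'$ be the vertices before and after the round, and let $a$ be the number of agents active at $x$. The two values in a link of $x$ still sum to $1$ at $x'$, unless it is a supply link with a newly waived pair. Call such a link \emph{broken}. If a pair in a broken link is fractional at $x'$, then its supply end is loose at $x'$: either the pair is waived, or it is the only nonzero term in its supply constraint.

Consider a piece that contains a pair fractional at $x'$. Walk from this pair along the piece toward the chosen pair. The pairs we visit stay fractional until we meet a broken link or reach the chosen pair, which is waived. In both cases the piece contains a fractional pair with a loose end at $x'$. By Lemma~\ref{lem:chains}, there are at most $2a$ such pieces, and there are at most $4a$ remainders. Writing $f_i'$ for the new counts, we get
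\[
\sum_{i\text{ active at }x}\frac{f_i'}{f_i}\ \le\ \frac{2a}{16}+\frac{4a}{32}\ =\ \frac a4 .
\]
So at most $a/2$ of these ratios exceed $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
Each $f_i$ can be halved in at most $\log m$ cutting rounds. While the number of active agents lies in an interval $(A/2,A]$, each cutting round produces more than $A/4$ halvings, out of at most $A\log m$ that remain. So there are at most $4\log m$ such rounds, and at most $4\log m\,(1+\log n)$ cutting rounds in all. The other branch runs at most once for each agent. This gives the bound on $|Z_i|$.

At the end, $x_i$ is a vertex $S_i$ of $Q_i$ with $q_i(S_i)\ge q_i\cdot x_i^*$. By Lemma~\ref{lem:support}, $v_i(X_i\cup Z_i)\ge v_i(S_i)\ge\bar v_i(x_i^*)$. The supply constraints make the bundles $X_i$ disjoint.

For the running time, we use two facts about rational polytopes defined by inequalities of polynomial bit length \cite[Chapter~6]{GLS88}. Linear optimization and separation are polynomially equivalent. Given either oracle, a point of the polytope can be written as a convex combination of vertices in polynomial time.

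Demand queries separate the dual program in Lemma~\ref{lem:support}, so we can compute $q_i$. We can maximize a linear function $c$ over $Q_i$ by a demand query at $q_i-\varepsilon c$, where $\varepsilon>0$ is sufficiently small and has polynomial bit length. Thus we can separate over $Q_i$ and over $K(Z)$. Every vertex with a positive coefficient in a decomposition of a point lies in the smallest face containing that point, which gives the vertices that the algorithm asks for. We find the agent blocks by testing whether $x_i\pm\varepsilon d\in Q_i$ for each $d$ of the form $\chi_a$ or $\chi_a-\chi_b$. Finally, each iteration ends at a vertex of some $K(Z)$, so bit lengths remain polynomial.
\end{proof}

\section{Applying the Rounding Theorem}\label{sec:applications}
Throughout this section, agents have gross substitutes valuations and \emph{entitlements} $w_i>0$ with $\sum_iw_i=1$.

\subsection{Welfare-Based Justice Criteria}
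As in \cite{VZ23}, a \emph{justice criterion} $\Psi$ is a ranking of utility vectors. We require only that it be monotone: raising utilities never makes a vector worse. Weighted leximin, weighted Nash welfare and weighted $p$-mean welfare are examples. The following is immediate from Theorem~\ref{thm:main}.

\begin{corr}\label{cor:criteria}
Let $\Psi$ be a monotone justice criterion that attains its maximum over fractional allocations. There are an allocation $X$ and goods $g_i$ such that the vector $(v_i(X_i+g_i))_{i\in N}$ is at least as good under $\Psi$ as the utility vector of every fractional allocation, and of every lottery over allocations.
\end{corr}

For a concave criterion, finding the best fractional allocation is a convex program. Theorem~\ref{thm:algo} rounds any solution of this program in polynomial time. For example, the fractional weighted egalitarian optimum is the value of a linear program that can be separated using Lemma~\ref{lem:support}. So we can compute in polynomial time an allocation in which every agent $i$ is within $O(\log m\log n)$ goods of the utility $w_i\cdot\max_Y\min_j v_j(Y_j)/w_j$, where $Y$ ranges over all allocations.

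\subsection{Fair Share Allocations}
The \emph{proportional share} of agent $i$ is $w_iv_i(G)$. The \emph{AnyPrice share} $\APS_i$ is the largest $z$ for which some lottery over bundles of value at least $z$ uses each good with probability at most $w_i$ \cite{BEF21}. For equal entitlements, the \emph{maximin share} $\MMS_i$ is the largest $z$ for which $G$ can be partitioned into $n$ bundles of value at least $z$ \cite{Bud11}.

\begin{corr}\label{cor:shares}
There are an allocation $X$ and goods $g_i$ with $v_i(X_i+g_i)\ge\max\{w_iv_i(G),\APS_i\}$ for all $i$. For equal entitlements, also $v_i(X_i+g_i)\ge\MMS_i$.
\end{corr}
\begin{proof}
Let $x^*_{ig}=w_i$ for all $i$ and $g$. For each of the three shares, some lottery with marginals at most $w_i$ has expected value at least that share. So each share is at most $\bar v_i(x_i^*)$, and Theorem~\ref{thm:main} applies.
\end{proof}

This also gives a multiplicative guarantee. For comparison, Ben Uziahu and Feige \cite{BUF23} obtain $\frac{10}{27}$ of the maximin share for submodular valuations. Chekuri et al.\ \cite{CKKM24} obtain $\frac12$ for separable piecewise linear concave valuations, which are a subclass of gross substitutes. We use the same standard reduction as the latter work.

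\begin{corr}\label{cor:half}
For equal entitlements, there is an allocation with $v_i(X_i)\ge\frac12\MMS_i$ for all $i$.
\end{corr}
\begin{proof}
We use induction on $n$. The claim is trivial if there is one agent or there are no goods. If some agent $i$ values a single good at $\frac12\MMS_i$ or more, give it to them and remove both. This does not decrease the maximin share of any other agent, so induction applies. Otherwise, Corollary~\ref{cor:shares} and submodularity give $v_i(X_i)\ge v_i(X_i+g_i)-v_i(\{g_i\})\ge\frac12\MMS_i$.
\end{proof}

\subsection{Competitive Equilibrium and Envy}\label{sec:equilibrium}
Suppose that each agent receives a budget $w_i$ of artificial money. Equilibria exist if agents buy lotteries \cite{HZ79,GPZ24}. Budish \cite{Bud11} obtains a deterministic approximate equilibrium for general preferences, but it may allocate some goods beyond their supply. Under gross substitutes, we can respect both supply and budgets exactly, at the cost of one good per agent.

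\begin{theorem}\label{thm:market}
There are prices $p\in\R_{\ge0}^G$ with $p(G)\le1$, an allocation $X$ and goods $g_i$ such that:
\begin{enumerate}[(a)]
\item $p(X_i)\le w_i$ for every agent $i$;
\item $v_i(X_i+g_i)\ge\Ex[v_i(S)]$ for every agent $i$ and every random bundle $S$ with $\Ex[p(S)]\le w_i$;
\item the unallocated goods satisfy $p(X_0)\le\sum_ip_{g_i}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first construct a fractional equilibrium in the usual way. We look for $x^*$ and $p$ such that each $x_i^*$ maximizes $\bar v_i$ over $\{x_i\in[0,1]^G:p\cdot x_i\le w_i\}$, and $p$ maximizes $\sum_gp_g(\sum_ix_{ig}^*-1)$ over $[0,2]^G$. The budget sets vary continuously with $p$ because $w_i>0$, so Kakutani's theorem gives such a pair. An overdemanded good would have price $2$, and the spending on it would exceed the total budget. So $x^*$ is a fractional allocation. Every good with a positive price is fully sold, and hence $p(G)=\sum_ip\cdot x_i^*\le1$.

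Agent $i$'s problem is a linear program over lotteries. Let $\mu_i\ge0$ be the multiplier of its budget constraint. An optimal lottery uses only bundles demanded at $\mu_ip$. So $x_i^*\in Q(v_i,\mu_ip)$, and every vertex $S$ of this polytope satisfies
\[
v_i(S)-\bar v_i(x_i^*)=\mu_i\big(p(S)-p\cdot x_i^*\big).
\]
Apply Theorem~\ref{thm:sandwich} with $Q_i=Q(v_i,\mu_ip)$ and $q_i=p$, and choose $g_i$ with $S_i^+\subseteq X_i+g_i$. Then $p(X_i)\le p(S_i^-)\le p\cdot x_i^*\le w_i$, which is (a). Next, $v_i(X_i+g_i)\ge v_i(S_i^+)\ge\bar v_i(x_i^*)$, which gives (b). Summing the inequalities $p(X_i)+p_{g_i}\ge p\cdot x_i^*$ gives (c).
\end{proof}

\begin{corr}\label{cor:envy}
The allocation of Theorem~\ref{thm:market} satisfies $v_i(X_i+g_i)\ge\min\{1,w_i/w_j\}\cdot v_i(X_j)$ for all $i,j\in N$. Moreover, no fractional allocation gives every agent $i$ more than $v_i(X_i+g_i)$.
\end{corr}
\begin{proof}
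By (a), agent $i$ can afford to receive $X_j$ with probability $\min\{1,w_i/w_j\}$ and nothing otherwise. So (b) gives the first claim. By (b), a fractional allocation that violates the second claim would have total price above $\sum_iw_i=1\ge p(G)$, which is impossible.
\end{proof}

\section{Limitations}\label{sec:limitations}
The loss of one good in Theorem~\ref{thm:main} is unavoidable. If $n$ additive agents value each of $n-1$ goods at $1$, each can have fractional utility $1-\frac1n$, but some agent receives nothing.

General Yankee Swap always maximizes utilitarian social welfare \cite{VZ23}. Our guarantee cannot be combined with this property, even when the fractional allocation has it.

\begin{example}
Arrange $m=2r$ goods on a cycle, with values alternating between $1$ and $2$. The cycle has two perfect matchings; associate one with each of two agents. For each edge of their matching, an agent gains the value of the better good they hold on that edge. These are weighted matroid rank valuations. Welfare $3r$ is the maximum, and it requires each agent to hold exactly one good on each of their edges. This happens only when one agent holds all goods of value $2$ and the other holds all goods of value $1$. The latter agent has utility $r$, and each additional good raises it by $1$. A fair coin between the two allocations gives each agent $3r/2$. So in every welfare maximizing allocation, some agent is at least $m/4$ goods short.
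\end{example}

Theorem~\ref{thm:main} also fails for submodular valuations, as a standard integrality gap example shows.

\begin{example}
Take four goods $a,b,c,d$ and two agents. Agent $1$ favors the pairs $\{a,b\}$ and $\{c,d\}$, and agent $2$ favors $\{a,c\}$ and $\{b,d\}$. A single good is worth $1$, a favored pair is worth $2$, any other pair is worth $\frac32$, and larger sets are worth $2$. These valuations are submodular. Giving each agent half of every good yields $\bar v_i=2$, but every allocation has welfare at most $\frac72$. Now take $r$ copies of the goods and add values across copies. Both agents have fractional utility $2r$, while in every allocation some agent has utility at most $7r/4$. That agent is at least $r/4=m/16$ goods short.
\end{example}

\section{Conclusions and Future Work}
Under gross substitutes, every fractional allocation can be rounded at the cost of one good per agent. Share, welfare and market guarantees therefore carry over from divisible to indivisible goods, as they do for additive valuations. The same market argument settles the fair representation conjecture for two matroids.

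The main open question is computational. We do not know whether a loss of one good, or of any constant number of goods, can be achieved in polynomial time. Our allocations also come with no incentive guarantee, unlike those of General Yankee Swap. Finally, it would be interesting to improve the factor $\frac12$ for the maximin share, and to extend Theorem~\ref{thm:matroids} to overlapping groups in which each element has a bounded number of memberships.

\end{document}
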